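\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cum}{cum}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\blam}{\boldsymbol{\lambda}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\begin{frontmatter}

\title{Gaussian and bootstrap couplings for largest eigenvalues of
matrix-valued empirical processes, below the concentration scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

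\begin{abstract}
The largest eigenvalue of a shifted sum of $n$ independent Hermitian
$d\times d$ matrices is the supremum of a non-centered empirical process
whose complexity grows linearly in $d$. We couple it with its Gaussian
counterpart with error $R+R^{1/3}\sigma^{2/3}$, up to powers of
$\log(dn)$. Here $R$ bounds the summands and $\sigma^2$ is the largest
variance of a quadratic form of the sum at a unit vector. No structure is
imposed on the summands, and the matrix variance does not appear. The
error falls below the concentration scale $\sigma$ as soon as $R$ does, a
condition that is optimal up to logarithms. The result extends to the
joint law of several largest eigenvalues, and it yields couplings for the
multiplier and empirical bootstraps of the largest one.
\end{abstract}

\begin{keyword}
coupling \sep empirical process \sep bootstrap \sep Gaussian approximation
\sep largest eigenvalue \sep universality
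\MSC[2020] 60B20 \sep 60F05 \sep 62E17 \sep 62G09
\end{keyword}
\end{frontmatter}

\section{Introduction}

Let $X,X_1,\dots,X_n$ be i.i.d.\ observations with law $P$ and empirical
measure $P_n$, and let $H$ be a measurable map from the sample space to
the space $\bH_d$ of Hermitian $d\times d$ matrices. Take standard normal
multipliers $e_i$ and multinomial counts $N_i$ with parameters
$(n;1/n,\dots,1/n)$, all independent of the data, and put
\begin{gather*}
\bG_nH=\frac1{\sqrt n}\sum_{i=1}^n(H(X_i)-PH),\\
\bG_n^eH=\frac1{\sqrt n}\sum_{i=1}^ne_i(H(X_i)-P_nH),\qquad
\bG_n^*H=\frac1{\sqrt n}\sum_{i=1}^n(N_i-1)H(X_i).
\end{gather*}
Write $G_PH$ for a centered Gaussian matrix with the covariance of $H(X)$,
and $\lambda$ for the largest eigenvalue. Given $B\in\bH_d$, we study
\[
Z=\lambda(B+\bG_nH)=\sup_{|v|=1}\{v^*Bv+\bG_nf_v\},\qquad
f_v(x)=v^*H(x)v,
\]
and its bootstrap versions $Z^e=\lambda(B+\bG_n^eH)$ and
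$Z^*=\lambda(B+\bG_n^*H)$. Our aim is to couple each of them with a copy
of $\lambda(B+G_PH)$. The probability space is assumed to carry an
additional independent uniform variable.

Chernozhukov, Chetverikov and Kato \cite{CCK14,CCK16} constructed such
couplings for suprema over VC type classes. For a class with envelope $b$,
variances at most $\sigma^2$ and complexity $K$, their Gaussian coupling
has error of the form
\begin{equation}\label{eq:cck}
\frac{bK}{n^{1/2-1/q}}+\frac{(b\sigma^2K^2)^{1/3}}{n^{1/6}},
\end{equation}
where $q$ is the number of moments of the envelope. If $H$ and $B$ are
diagonal, then $Z$ is a maximum of $d$ sums and $K$ is logarithmic in $d$.
That case is now well understood: Lopes and Masini \cite{LM26} and
Chernozhukov, Chetverikov, Kato and Koike \cite{CCKK26} reach the rate
$n^{-1/2}$, up to logarithms, for arbitrary covariance. For general $H$,
however, $K$ is of order $d\log n$, because the whole sphere has to be
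covered. Bootstrap results for operator norms
\cite{HXZ18,LEM23,L22,G23} treat sample covariance matrices, under
restrictions on the dimension, the effective rank or the decay of the
population eigenvalues.

We show that a bound of the form \eqref{eq:cck} holds for every $H$ with
$K$ replaced by powers of $\log(dn)$. Thus the logarithmic dependence on
the dimension, which is the main reason why the theory of maxima is
useful, does not require commutativity. The result covers operator norms
(by Hermitian dilation), maxima of many Euclidean or operator norms (by
direct sums), and sparse eigenvalues (by the direct sum of all principal
submatrices of a given size).

The closest work is the universality theory of Brailovskaya and van Handel
\cite{BvH24}. Let $W$ be a sum of independent centered matrices of norm at
most $R$, let $G$ be its Gaussian counterpart, and let
$\sigma^2=\sup_{|v|=1}\bE(v^*Wv)^2$. Their Corollary~2.7 gives, with high
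probability and up to logarithms,
\begin{equation}\label{eq:bvh}
|\lambda(B+W)-\lambda(B+G)|\lesssim \sigma+R^{1/3}\|\bE W^2\|^{1/3}+R .
\end{equation}
Tropp \cite{T26a} proved a one-sided bound with
$\{R\,\bE\lambda(G)\}^{1/2}$ as the middle term; see also \cite{T26b}.
These estimates locate the eigenvalue but say nothing about its law, since
$\sigma$ already bounds the standard deviation of $\lambda(B+G)$.
Brailovskaya and van Handel point this out, and ask for a formulation of
universality at the scale of the fluctuations in general models
\cite[Section 1.2]{BvH24}. Theorem~\ref{thm:main} below gives one for the
largest eigenvalues. For a suitable coupling it deletes the first term of
\eqref{eq:bvh}, and it replaces $\|\bE W^2\|$ by $\sigma^2$, which can be
smaller by a factor of order $d$.

The proof has two parts. The first compares a compound Poisson matrix with
a Gaussian one, to an accuracy given by the jump size plus the
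concentration scale. It uses analytic dependence on the jump size, in the
spirit of the polynomial method of Chen, Garza-Vargas, Tropp and van Handel
\cite{CGTV24}, and a matrix form of the level-one inequality \cite{Tal96}.
The second part gets below the concentration scale. We move all the
non-Gaussianity of $W$ into a compound Poisson component with larger jumps
that carries only a small fraction of the variance. Conditionally on the
rest, this component barely makes the eigenvalue fluctuate, and the first
part applies to it. The transfer uses moment matching measures, as in
\cite{LNS99}, and Lindeberg's method with a smooth maximum, as in
\cite{C06,CCK16}. Starting an interpolation from a small Gaussian
component is a device that also appears in \cite{CCKK26}.

The condition under which our approximation is valid is sharp up to
logarithms, but we do not claim that the rate is. We have not been able to
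prove the rate $n^{-1/2}$ for general $H$, and for diagonal $H$ the results
of \cite{LM26,CCKK26} remain stronger. The powers of the logarithm have
not been optimized.

Section~\ref{sec:main} states the couplings, and Section~\ref{sec:aux}
states two auxiliary theorems on compound Poisson matrices. The proofs are
in Sections~\ref{sec:proofs} and~\ref{sec:proofsaux}, and
Section~\ref{sec:tools} collects standard tools.

\subsection{Notation}
The letter $C$ denotes universal constants, and $\ell=\log(ed)$. On
$\bH_d$ we use $\ip{A}{A'}=\tr AA'$, the operator norm $\|\cdot\|$, the
trace norm $\|\cdot\|_1$ and the ordered eigenvalues
$\lambda=\lambda_1\ge\lambda_2\ge\cdots$. A \emph{state} is a positive
semidefinite matrix of trace one. The normalized projection $\rho(Y)$ onto
the top eigenspace of $Y$ is a state and a subgradient of $\lambda$ at $Y$.

The \emph{weak variance} of a centered random matrix $W$ is
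$\sup_{|v|=1}\bE(v^*Wv)^2$. If it is at most $\sigma^2$, then convexity and
polarization give, for every state $\rho$,
\begin{equation}\label{eq:weak}
\bE\ip{\rho}{W}^2\le\sigma^2,\qquad
\bE\|W\|^2\le\bE\tr W^2\le2d^2\sigma^2 .
\end{equation}
Moments $\bE W^{\otimes j}$ and cumulants $\cum_j(W)$ are tensors over the
real vector space $\bH_d$. For a finite measure $\nu$ on $\bH_d$ with
bounded support, $\Pi_\nu$ is the centered compound Poisson matrix with
L\'evy measure $\nu$, so that $\cum_j(\Pi_\nu)=\int A^{\otimes j}d\nu$ for
$j\ge2$. The centered Gaussian matrix with the same covariance is $G_\nu$.
Finally, $\mW$ is the $L^1$ Wasserstein distance between laws on $\R$, and
$E^\delta$ is the closed $\delta$-enlargement of $E\subset\R^J$ in the
maximum norm.

\section{Main results}\label{sec:main}

We begin with bounded summands that need not be identically distributed.

\begin{theorem}[Coupling for the largest eigenvalues]\label{thm:main}
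Let $W_1,\dots,W_n$ be independent centered random elements of $\bH_d$
with $\|W_i\|\le R$. Suppose that $W=\sum_iW_i$ has weak variance at most
$\sigma^2$, and let $G$ be centered Gaussian with the covariance of $W$.
Fix $B\in\bH_d$, $1\le J\le d$ and $L\ge\log(edn)$, and put
\[
\delta=L^6R+(L^{11}R\sigma^2)^{1/3}.
\]
Then there is a random vector $(\tilde Z_j)_{j\le J}$, distributed as
$(\lambda_j(B+G))_{j\le J}$, such that
\[
\bP\Big\{\max_{j\le J}|\lambda_j(B+W)-\tilde Z_j|>CJ^7\delta\Big\}
\le e^{-L}.
\]
If $\bE W_i^{\otimes3}=0$ for all $i$, one can take
$\delta=L^6R+(L^8R\sigma)^{1/2}$.
\end{theorem}

\begin{remark}[Universality of the fluctuations]
Let $\tau\le\sigma$ be the standard deviation of $\lambda(B+G)$, and let
$L=\log(edn)\to\infty$. If
\[
L^{11}R\sigma^2=o(\tau^3),
\]
then $\delta=o(\tau)$. Hence $\lambda(B+W)$ and $\lambda(B+G)$, centered at
$\bE\lambda(B+G)$ and divided by $\tau$, have the same limit laws, whatever
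these may be. When $\tau\asymp\sigma$ the condition reads
$L^{11}R=o(\sigma)$. When $\tau\ll\sigma$, as in the Tracy--Widom regime,
it is stronger, and we do not claim that it is sharp there.
\end{remark}

We now return to the empirical process, with a possibly unbounded envelope
$F=\|H\|$. We assume the following.
\begin{enumerate}
\item[(A)] $\Var f_v(X)\le\sigma^2$ for all unit vectors $v$, where
$\sigma>0$.
\item[(B)] $(PF^q)^{1/q}\le b$ for some $q\in[2,\infty)$.
\end{enumerate}
Put $K_n=\log(edn)$, $b_n=bn^{1/q}$ and
\[
\delta_n=\frac{b_nK_n^6}{n^{1/2}}
+\frac{(b_n\sigma^2K_n^{11})^{1/3}}{n^{1/6}} .
\]
If $F\le b$, the choice $q=2\vee\log n$ gives $b_n\le eb$.

\begin{theorem}[Coupling for the empirical process]\label{thm:emp}
Under \textup{(A)} and \textup{(B)}, there is a random variable
$\tilde Z$, distributed as $\lambda(B+G_PH)$, with
$\bE|Z-\tilde Z|\le C\delta_n$.
\end{theorem}

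\begin{theorem}[Couplings for the multiplier and empirical bootstraps]
\label{thm:boot}
Under \textup{(A)} and \textup{(B)}, there are random variables
$\tilde Z^e$ and $\tilde Z^*$, each independent of $X_1,\dots,X_n$ and
distributed as $\lambda(B+G_PH)$, with
\[
\bE|Z^e-\tilde Z^e|\le Cq\delta_n,\qquad
\bE|Z^*-\tilde Z^*|\le Cq\delta_n .
\]
\end{theorem}

\begin{remark}[Sample covariance matrices, and sharpness]
Let $H(x)=xx^T$ on $\R^d$, where $\bE(v^TX)^4\le1$ for unit $v$ and
$|X|^2\le b$. All three coupling errors tend to zero if
$bK_n^{14}=o(\sqrt n)$. Nothing else is required of the law of $X$, and
$d$ may be much larger than $n$. The operator norm is covered by taking
$H\oplus(-H)$.

The threshold $b/\sigma\approx\sqrt n$ cannot be improved, even for
Gaussian data. Let $X\sim N(0,I_d)$ and $B=0$, with
$\log n\le d=o(n)$. Then $\sigma^2=2$, and (B) holds with $q=\log n$ and
$b\asymp d$. By \cite{EK03}, $Z=2\sqrt d+d/\sqrt n+o_\bP(1)$. On the other
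hand $G_PH$ is a GOE matrix, whose largest eigenvalue is
$2\sqrt d+o_\bP(1)$. So a coupling with vanishing error requires
$d=o(\sqrt n)$, and Theorem~\ref{thm:emp} provides one when
$dK_n^{11}=o(\sqrt n)$. For $d\ge\sqrt n$ the example attains $\delta_n$
up to logarithms.
\end{remark}

\begin{remark}[Distribution functions]
By Markov's inequality, Theorems~\ref{thm:emp} and~\ref{thm:boot} give, for
every $\eps>0$,
\[
\bE\sup_x|\bP(Z\le x)-\bP(Z^e\le x\mid X_1,\dots,X_n)|
\le\frac{Cq\delta_n}{\eps}+2\sup_x\bP(|\tilde Z-x|\le\eps),
\]
and the same holds for $Z^*$. As in \cite{CCK16}, the last term is a
question about the Gaussian model alone.
\end{remark}

\begin{remark}[The form of the shift]
In \cite{CCK16} the shift is an arbitrary functional on the class. Here it
has to be restricted. Let $u_0,\dots,u_n$ be the standard basis, and let
$W_i=R\epsilon_i(u_0u_i^T+u_iu_0^T)$ with independent signs $\epsilon_i$,
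so that $\sigma=R$. Replace $v^*Bv$ by $-2R|v_0|\sum_{i\ge1}|v_i|$. The
supremum is then $0$. Its Gaussian counterpart is
$R\{\sum_i(|e_i|-1)_+^2\}^{1/2}$, which is of order $R\sqrt n$. Thus no
argument that treats $\{f_v\}$ as an abstract class with an arbitrary shift
can prove Theorem~\ref{thm:main}.
\end{remark}

\section{Auxiliary results for compound Poisson matrices}\label{sec:aux}

In this section $B\in\bH_d$ is arbitrary, $\nu$ is a finite measure on
$\{\|A\|\le r\}$, and $\Pi_\nu$ has weak variance at most $s^2$, with
$s>0$.

\begin{theorem}\label{thm:conc}
Let $\xi=\lambda(B+\Pi_\nu)-\bE\lambda(B+\Pi_\nu)$ and
$\kappa^2=4s^2+16\ell^2r^2$. Then $\bE e^{\pm\xi/\kappa}\le e$. The same
holds for $G_\nu$, with $\kappa=2s$.
\end{theorem}

Talagrand's concentration inequality would add $r\,\bE\|\Pi_\nu\|$ to the
variance. The absence of this term is essential below.

\begin{theorem}\label{thm:mean}
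We have
$|\bE\lambda(B+\Pi_\nu)-\bE\lambda(B+G_\nu)|\le C\ell^3(s+\ell r)$.
\end{theorem}

By Markov's inequality, the two theorems imply that for $L\ge\ell$ and any
joint law of $\Pi_\nu$ and $G_\nu$,
\begin{equation}\label{eq:swap}
\bP\{|\lambda(B+\Pi_\nu)-\lambda(B+G_\nu)|>CL^3(s+Lr)\}\le e^{-2L}.
\end{equation}

\section{Proofs for Section \ref{sec:main}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

The following lemma writes the higher cumulants of a bounded matrix as a
difference of cumulants of two compound Poisson matrices. The larger the
jumps, the less variance these need.

\begin{lemma}\label{lem:match}
Let $k\ge3$, $R,r>0$ and $a_3,\dots,a_k\ge0$. There are numbers
$\alpha^\pm\ge0$ with
\[
\alpha^++\alpha^-\le4\sum_{j=3}^ka_j(6ekR/r)^{j-2}
\]
and the following property. For every centered random matrix $V$ with
$\|V\|\le R$, there are finite measures $\nu^\pm$ on $\{\|A\|\le r\}$,
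carried by the linear span of the support of $V$, such that
\[
\int A^{\otimes2}d\nu^\pm=\alpha^\pm\,\bE V^{\otimes2},\qquad
\int A^{\otimes j}d(\nu^+-\nu^-)=a_j\cum_j(V),\quad3\le j\le k.
\]
\end{lemma}

\begin{proof}
Let $S_l$ be the sum of $l$ independent copies of $V$. By the
moment--cumulant formula, $l\mapsto\bE S_l^{\otimes j}$ is a polynomial of
degree at most $j$. It vanishes at $0$, where its derivative is
$\cum_j(V)$. Lagrange interpolation at $0,1,\dots,j$ therefore gives
\[
\cum_j(V)=\sum_{l=1}^jc_{jl}\,\bE S_l^{\otimes j},\qquad
c_{jl}=\frac{(-1)^{l-1}}l\binom jl,\qquad\sum_{l=1}^jl|c_{jl}|\le2^j .
\]
Take the signed measures $m_h$ of Lemma~\ref{lem:coef}, put
$\gamma_j=r/(jR)$, and consider the finite sum
\[
\sum_{j=3}^k\sum_{l=1}^j\sum_u
a_jc_{jl}\gamma_j^{-j}u^{-2}m_{j-2}(\{u\})\;
\mathrm{Law}(\gamma_juS_l),
\]
where $u$ runs over the support of $m_{j-2}$. Let $\nu^+$ collect the terms
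with positive coefficient, and let $-\nu^-$ collect the others. All the
laws are carried by $\{\|A\|\le r\}$. For $3\le i\le k$ we have
$\int u^{i-2}dm_{j-2}=1\{i=j\}$, so the $i$th moment of the sum is
$a_i\cum_i(V)$. Since $\bE S_l^{\otimes2}=l\,\bE V^{\otimes2}$, the second
moments have the stated form, with
\[
\alpha^++\alpha^-\le\sum_{j=3}^ka_j2^j
\Big(\frac{jR}r\Big)^{j-2}\Big(\frac{ek}{j-2}\Big)^{j-2}.
\]
It remains to note that $j/(j-2)\le3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf Step 1}. We first reduce to largest eigenvalues of blocks. Let
$Y^{[j]}$ be the restriction to the $j$th exterior power of
$Y\otimes I\otimes\dots\otimes I+\dots+I\otimes\dots\otimes I\otimes Y$.
It is linear in $Y$, and
$\lambda(Y^{[j]})=\lambda_1(Y)+\dots+\lambda_j(Y)$. Its quadratic form at a
unit vector equals $j\ip{\rho}{Y}$ for a state $\rho$ that does not depend
on $Y$. Passing to $\bigoplus_{j\le J}Y^{[j]}$ therefore replaces
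$(R,\sigma,L)$ by $(JR,J\sigma,2JL)$.

So we may assume that $B$ and the $W_i$ are block diagonal with $J$ common
blocks and that $L\ge J\vee\log(edn)$. Let $\blam(Y)\in\R^J$ list the
largest eigenvalues of the blocks of $Y$. It suffices to couple
$\blam(B+W)$ and $\blam(B+G)$ within $C\delta$, with failure probability
$e^{-L}$. We may also assume that $L$ exceeds a large universal constant,
and that $\sigma^2$ is the exact weak variance and is positive. In
particular $\sigma^2\le nR^2$.

We say that $Y\to Y'$ \emph{at cost} $(h,\gamma)$ if
\[
\bP\{\blam(Y)\in E\}\le\bP\{\blam(Y')\in E^h\}+\gamma
\quad\text{for all Borel }E\subset\R^J.
\]
Costs add along chains. By Lemma~\ref{lem:strassen}, we have to show that
$B+W\to B+G$ at cost $(C\delta,e^{-L})$. Take $G=\sum_iG_i$ independent of
$W$, where the $G_i$ are independent and $G_i$ is centered Gaussian with
the covariance of $W_i$. Put
\[
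Y_\theta=B+\sqrt{1-\theta}\,W+\sqrt\theta\,G,\qquad0\le\theta\le1 .
\]
Let $m=2$ if the third moments vanish, and $m=1$ otherwise. In Steps 2--4
we show that for $0<\theta<\theta'\le1$,
\begin{equation}\label{eq:step}
Y_\theta\to Y_{\theta'}\ \text{ at cost }\
\big(CL^3\sqrt\theta\,\sigma+CL^5R(\theta'/\theta)^{1/m},\ CLe^{-2L}\big).
\end{equation}

\medskip
{\bf Step 2}. Let $k=\lceil4L\rceil$ and $r=C_*kR(\theta'/\theta)^{1/m}$,
with $C_*$ a large universal constant. Put
\[
a_j=(1-\theta)^{j/2}-(1-\theta')^{j/2}\in[0,j\theta'/2],
\]
except that $a_3=0$ when $m=2$. Apply Lemma~\ref{lem:match} to each $W_i$,
obtaining measures $\nu_i^\pm$. With $x=6ekR/r$, and for $C_*$ large,
\[
\alpha^++\alpha^-\le2\theta'\sum_{j\ge m+2}jx^{j-2}
\le C\theta'x^m\le\theta .
\]
We can thus define, using independent components,
\begin{align*}
U_i&=\sqrt{1-\theta}\,W_i+\Pi_{\nu_i^-}+\sqrt{\theta-\alpha^-}\,G_i,\\
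U_i'&=\sqrt{1-\theta'}\,W_i+\Pi_{\nu_i^+}+\sqrt{\theta'-\alpha^+}\,G_i .
\end{align*}
Both are centered and have the covariance of $W_i$. By the choice of $a_j$,
their cumulants of orders $3,\dots,k$ agree. Hence $U_i$ and $U_i'$ have
the same moments up to order $k$.

\medskip
{\bf Step 3}. With $\nu=\sum_i\nu_i^-$, the matrix $B+\sum_iU_i$ is
distributed as
\[
\big(B+\sqrt{1-\theta}\,W+\sqrt{\theta-\alpha^-}\,G\big)+\Pi_\nu .
\]
The covariance of $\Pi_\nu$ is $\alpha^-$ times that of $W$. So its weak
variance is at most $\theta\sigma^2$, and replacing $\Pi_\nu$ by $G_\nu$
produces the law of $Y_\theta$. Condition on the matrix in parentheses and
apply \eqref{eq:swap} to each block. This shows that
$Y_\theta\to B+\sum_iU_i$ at cost
\[
\big(CL^3(\sqrt\theta\,\sigma+Lr),\ Le^{-2L}\big).
\]
As $\alpha^+\le\theta$, the same argument gives
$B+\sum_iU_i'\to Y_{\theta'}$ at the same cost.

\medskip
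{\bf Step 4}. We compare $B+\sum_iU_i$ with $B+\sum_iU_i'$. Let
$\beta=1/\{4e(k+1)r\}$ and $h=3L/\beta$, so that $h\le CL^2r$. Given a
Borel set $E\subset\R^J$, let $g$ be the convolution of the indicator of
$E^h$ with the $N(0,\beta^{-2}I_J)$ density. Let $f(Y)$ be the value of $g$
at the vector obtained by applying the smooth maximum $F_\beta$ of
Lemma~\ref{lem:soft} to each block of $Y$. We have
$0\le F_\beta-\lambda\le L/\beta$ on each block, and
$2Je^{-2L^2}\le e^{-2L}$. Therefore
\begin{equation}\label{eq:sandwich}
1\{\blam(Y)\in E\}-e^{-2L}\le f(Y)\le1\{\blam(Y)\in E^{2h}\}+e^{-2L}.
\end{equation}
The function $g$ is entire, with $|g(x+iy)|\le\exp(\beta^2|y|^2/2)$. By
Lemma~\ref{lem:soft}, the map $z\mapsto f(Y+zA)$ is then analytic and
bounded by $e^{J/8}\le e^L$ for $|z|\le1/(4\beta\|A\|)$, for all block
diagonal $Y$ and $A$. By Cauchy's estimate, the Taylor expansion of
$f(Y+A)$ to order $k$ in $A$ has remainder at most
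$e^L(4\beta\|A\|)^{k+1}$.

Since $R\le r$, Lemma~\ref{lem:laplace} gives $\bE e^{\|U_i\|/r}\le2ed$.
Hence
\[
\bE(4\beta\|U_i\|)^{k+1}\le2ed\,\{4\beta(k+1)r\}^{k+1}=2de^{-k},
\]
and likewise for $U_i'$. Replace $U_i$ by $U_i'$ one index at a time. The
Taylor polynomials have equal expectations by Step 2, so
\[
\Big|\bE f\Big(B+\sum_iU_i\Big)-\bE f\Big(B+\sum_iU_i'\Big)\Big|
\le4nd\,e^{L-k}\le2e^{-2L}.
\]
With \eqref{eq:sandwich}, this shows that $B+\sum_iU_i\to B+\sum_iU_i'$ at
cost $(CL^2r,4e^{-2L})$. Together with Step 3, it proves \eqref{eq:step}.

\medskip
{\bf Step 5}. Let $\theta_*=\min\{1,(L^2R/\sigma)^{2m/(m+2)}\}$,
$\theta_j=2^{-j}\theta_*$ and $M=\lceil9L\rceil$. Then
$\theta_M\le e^{-6L}$, and \eqref{eq:weak} gives
\[
\bE\|Y_0-Y_{\theta_M}\|\le\sqrt{\theta_M}\,\bE(\|W\|+\|G\|)
\le3e^{-3L}d\sqrt n\,R\le2e^{-2L}R .
\]
So $Y_0\to Y_{\theta_M}$ at cost $(R,2e^{-2L})$. Now apply \eqref{eq:step}
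along $\theta_M,\theta_{M-1},\dots,\theta_0=\theta_*$, and once more from
$\theta_*$ to $1$ if $\theta_*<1$. The total enlargement is at most
\[
C\big(L^3\sqrt{\theta_*}\,\sigma+L^6R+L^5R\,\theta_*^{-1/m}\big)
\le C\delta .
\]
The total probability is at most $CL^2e^{-2L}\le e^{-L}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:emp}}

The distance $\mW$ is attained by the quantile coupling. This coupling can
be realized with the additional uniform variable, also conditionally on
the data. In this proof and the next it therefore suffices to bound $\mW$.
Doubling $b$ if necessary, we assume in both proofs that $PH=0$.

Apply Theorem~\ref{thm:main} with $J=1$, $L=2K_n$ and the exact weak
variance. By \eqref{eq:weak} and the Cauchy--Schwarz inequality, the
exceptional event contributes at most $3e^{-K_n}d\sqrt n\,R\le2R$ to the
mean error. Thus
\begin{equation}\label{eq:w1}
\mW(\lambda(B+W),\lambda(B+G))\le
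C\{K_n^6R+(K_n^{11}R\sigma^2)^{1/3}\}.
\end{equation}

Write $H=H'+H''$ with $H'=H1\{F\le b_n\}$. Then $\bG_nH'$ is a sum of
independent centered matrices of norm at most $2b_n/\sqrt n$. Its weak
variance is at most $\sup_vPf_v^2\le\sigma^2$. By \eqref{eq:w1}, the claim
holds for $H'$. Take $G_PH'$ and $G_PH''$ jointly Gaussian with the
covariance of $(H'(X),H''(X))$, so that their sum is $G_PH$. Since
$PF^q\le b_n^q/n$, Lemma~\ref{lem:laplace} gives
\begin{align*}
\bE\|\bG_nH''\|&\le2\sqrt n\,P(F1\{F>b_n\})\le2b_n/\sqrt n,\\
\bE\|G_PH''\|&\le C\{\ell\,P(F^21\{F>b_n\})\}^{1/2}
\le C\sqrt\ell\,b_n/\sqrt n .
\end{align*}
The theorem follows because $\lambda$ is $1$-Lipschitz.\qed

\subsection{Proof of Theorem \ref{thm:boot}}

Let $\hat Z$ be $Z^e$ or $Z^*$. In the first case let $w_i=e_i$. In the
second, let the $w_i+1$ be independent Poisson variables of mean one,
independent of the data. Write $\bE_w$ for expectation given the data, and
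put
\[
A_i=\frac{H(X_i)}{\sqrt n},\qquad\bar A=\frac1n\sum_iA_i,\qquad
V=\lambda\Big(B+\sum_iw_iA_i\Big),\qquad
\eta=\frac{b_n\sqrt\ell}{\sqrt n}.
\]
For $a\in\R$, let $\varphi_a=(\lambda-a)_+$, a convex $1$-Lipschitz
function on $\bH_d$. Define $\Gamma(a)=\bE_w(V-a)_+$ and
$\hat\Gamma(a)=\bE_w(\hat Z-a)_+$.

\medskip
{\bf Step 1}. The matrices $w_iH(X_i)$ are i.i.d.\ and centered, with the
covariance of $H(X)$. They satisfy (B) with $Cqb$ in place of $b$. By
Theorem~\ref{thm:emp}, the unconditional law of $V$ satisfies
\begin{equation}\label{eq:uncond}
\mW(V,\tilde Z)\le Cq\delta_n .
\end{equation}

\medskip
{\bf Step 2}. We show that $\Var\Gamma(a)\le C\eta^2$. The matrix
$\varrho=1\{V>a\}\rho(B+\sum_iw_iA_i)$ is a subgradient of $\varphi_a$. Let
$c_i=\|\bE_ww_i\varrho\|_1\le1$, and let $Q_i$ be the matrix sign of
$\bE_ww_i\varrho$. By Lemma~\ref{lem:laplace} with $\theta=1/2$,
\[
\sum_ic_i^2=\bE_w\Big\langle\varrho,\sum_iw_ic_iQ_i\Big\rangle
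\le\bE_w\Big\|\sum_iw_ic_iQ_i\Big\|
\le2\log(2d)+\frac12\sum_ic_i^2 .
\]
Hence $\sum_ic_i^2\le4\ell$ for every data set. Let $\Gamma_i(a)$ be
defined as $\Gamma(a)$ with the $i$th summand deleted. Jensen's inequality
and the subgradient inequality give
\[
0\le\Gamma(a)-\Gamma_i(a)\le\bE_w\ip{\varrho}{w_iA_i}\le c_i\|A_i\| .
\]
By the Efron--Stein inequality \cite[Theorem 3.1]{BLM13},
\[
\Var\Gamma(a)\le4\ell\,\bE\max_i\|A_i\|^2\le4\eta^2 .
\]

\medskip
{\bf Step 3}. We show that $\bE|\hat\Gamma(a)-\Gamma(a)|\le C\eta$. By
Lemma~\ref{lem:laplace},
\[
\bE\Big\|\bar A\sum_iw_i\Big\|\le n^{-1/2}\,\bE\Big\|\sum_iA_i\Big\|
\le C\eta .
\]
So $A_i$ may be replaced by $A_i-\bar A$ in the definition of $\Gamma$.
This settles the case of $Z^e$.

For $Z^*$, let $T_j$ be the sum of $j$ independent uniform draws from
$A_1-\bar A,\dots,A_n-\bar A$, and let $\phi_j=\bE_w\varphi_a(B+T_j)$. Then
$\hat\Gamma(a)=\phi_n$. Moreover, $\sum_iw_i(A_i-\bar A)$ has the
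conditional law of $T_N$, with $N$ an independent Poisson variable of mean
$n$. For $j<j'$, the conditional mean of $T_{j'}$ given $T_j$ is $T_j$,
and that of $T_j$ given $T_{j'}$ is $(j/j')T_{j'}$. Jensen's inequality and
Lemma~\ref{lem:laplace} give
\[
0\le\phi_{j'}-\phi_j\le\frac{j'-j}{j'}\,\bE_w\|T_{j'}\|
\le C(j'-j)\Big(\frac\ell{nj'}\sum_i\|A_i\|^2\Big)^{1/2}.
\]
Hence $\bE|\phi_N-\phi_n|\le Cb\sqrt\ell\,\bE|N-n|/n\le C\eta$.

\medskip
{\bf Step 4}. Let $\hat\mu$ be the conditional law of $\hat Z$ and
$\bar\mu$ the unconditional law of $V$. By Steps 2 and 3,
\begin{equation}\label{eq:stoploss}
\bE|\hat\Gamma(a)-\bE\Gamma(a)|\le C\eta\quad\text{for all }a .
\end{equation}
Letting $a\to-\infty$ and using Fatou's lemma, we get the same bound for
the difference of the means of $\hat\mu$ and $\bar\mu$. Since
$(a-x)_+=(x-a)_+-x+a$, it also holds for the integrals of $(a-x)_+$.

Put $h=(\eta\sigma^2)^{1/3}$, $D=\sigma^2/h$ and $z_0=\bE\tilde Z$.
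Convolve $\hat\mu$ and $\bar\mu$ with the uniform law on $[0,h]$, which
changes their distance by at most $h$. The survival function of the first
convolution is $\{\hat\Gamma(x-h)-\hat\Gamma(x)\}/h$, and similarly for the
second. Recall that $\mW$ is the $L^1$ distance between survival
functions. By \eqref{eq:stoploss}, the interval $[z_0-D,z_0+D+h]$
contributes at most $C\eta(D+h)/h\le C(h+\eta)$ in expectation. The two
remaining half-lines contribute at most
\[
2\,\bE(|V-z_0|-D)_++C\eta\le2\,\mW(V,\tilde Z)+2\sigma^2/D+C\eta,
\]
where we used the Gaussian Poincar\'e bound $\Var\tilde Z\le\sigma^2$. As
$h+\eta\le C\delta_n$, \eqref{eq:uncond} gives
$\bE\,\mW(\hat\mu,\bar\mu)\le Cq\delta_n$. Another use of
\eqref{eq:uncond} completes the proof.\qed

\section{Proofs for Section \ref{sec:aux}}\label{sec:proofsaux}

\subsection{Proof of Theorem \ref{thm:conc}}

The Gaussian case is the Gaussian concentration inequality. For the Poisson
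case, let $\tilde N$ be a compensated Poisson random measure on
$[0,1]\times\bH_d$ with intensity $du\otimes\nu$. Put
$\Pi(u)=\int_{[0,u]\times\bH_d}A\,d\tilde N$, so that $\Pi(1)=\Pi_\nu$. For
fixed $u$ and $Y$, let
\[
T=Y+\Pi(1)-\Pi(u),\qquad D_u(Y,A)=\bE\{\lambda(T+A)-\lambda(T)\}.
\]
The martingale representation on Poisson space \cite{LP11} reads
\begin{equation}\label{eq:clark}
\xi=\int D_u(B+\Pi(u-),A)\,\tilde N(du,dA).
\end{equation}
We bound the integrand in $L^2(\nu)$, uniformly in $Y$.

Let $\rho_A=\bE\rho(T+A)$ and $c(A)=\|\rho_A-\rho_0\|_1\le2$. The
subgradient inequality gives
$\ip{\rho_0}{A}\le D_u(Y,A)\le\ip{\rho_A}{A}$. Hence
\begin{equation}\label{eq:D}
|D_u(Y,A)|\le|\ip{\rho_0}{A}|+rc(A).
\end{equation}
Let $Q(A)$ be the matrix sign of $\rho_A-\rho_0$, and put
\[
M=\int_{(u,1]\times\bH_d}c(A)Q(A)\,d\tilde N,\qquad
v=(1-u)\int c^2\,d\nu<\infty .
\]
By the Mecke formula,
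\[
\bE\ip{\rho(T)}{M}=(1-u)\int c(A)\ip{\rho_A-\rho_0}{Q(A)}\,\nu(dA)=v .
\]
On the other hand, $\ip{\rho(T)}{M}\le\lambda(M)$, the jumps of $M$ have
norm at most $2$, and $\|\bE M^2\|\le v$. Lemma~\ref{lem:laplace} with
$\theta=1/2$ gives $v\le2\log d+v/2$, that is, $v\le4\log d$.

Combining this with \eqref{eq:D}, \eqref{eq:weak} and the trivial bound
$|D_u(Y,A)|\le\|A\|$, we obtain
\[
\int D_u(Y,A)^2\,\nu(dA)\le
\min\Big\{2s^2+\frac{8r^2\log d}{1-u},\ 2d^2s^2\Big\}.
\]
Use the first bound for $u\le1-d^{-2}$ and the second for larger $u$. The
predictable quadratic variation in \eqref{eq:clark} is then at most
$4s^2+16r^2\log^2d\le\kappa^2$. The jumps are at most $r\le\kappa$ in
absolute value, and $e^x-1-x\le x^2$ for $|x|\le1$. The exponential
martingale of $\pm\xi/\kappa$ now gives the claim.\qed

\subsection{Proof of Theorem \ref{thm:mean}}

We treat the jump size as a real parameter. Let $\mu$ be the image of
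$r^2\nu$ under $A\mapsto A/r$, a finite measure on the unit ball. For
$t\ne0$, let $\Pi_t$ be the centered compound Poisson matrix whose L\'evy
measure is the image of $t^{-2}\mu$ under $A\mapsto tA$. Let
$\Pi_0=G_\nu$. Then $\Pi_r=\Pi_\nu$, and for all real $t$,
\begin{equation}\label{eq:cum}
\cum_j(\Pi_t)=t^{j-2}\int A^{\otimes j}d\mu,\qquad j\ge2 .
\end{equation}
Put
\[
\Lambda(t)=\bE\lambda(B+\Pi_t),\qquad
\kappa(t)=(4s^2+16\ell^2t^2)^{1/2}.
\]
By Theorem~\ref{thm:conc}, $\xi_t=\lambda(B+\Pi_t)-\Lambda(t)$ satisfies
$\bE e^{\pm\xi_t/\kappa(t)}\le e$. We will show that $\Lambda$ is nearly
convex. Since it is also bounded, it cannot vary quickly. The first lemma
gives crude bounds, which are needed only at very small and very large
scales.

\begin{lemma}\label{lem:crude}
For all real $t,t'$ we have $0\le\Lambda(t)-\lambda(B)\le2ds$ and
\[
|\Lambda(t)-\Lambda(t')|\le C(\ell^2d^2s^2|t-t'|)^{1/3}.
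\]
\end{lemma}

\begin{proof}
The first claim follows from Jensen's inequality and \eqref{eq:weak}. The
L\'evy process with law $\Pi_t$ at time one has generator
\[
\mathcal L_tf(Y)=\int\!\int_0^1(1-y)\,\partial_A^2f(Y+ytA)\,dy\,\mu(dA),
\]
also when $t=0$. By Lemma~\ref{lem:soft} and \eqref{eq:weak},
\[
|\mathcal L_tF_\beta-\mathcal L_{t'}F_\beta|
\le C\beta^2|t-t'|\int\|A\|^3d\mu\le C\beta^2d^2s^2|t-t'| .
\]
Run the first process for time $u$ and an independent copy of the second
for time $1-u$, and differentiate in $u$. This gives
$|\Lambda(t)-\Lambda(t')|\le\ell/\beta+C\beta^2d^2s^2|t-t'|$. Now optimize
over $\beta$.
\end{proof}

Below, $\cosh(K\sqrt x)=\sum_jK^{2j}x^j/(2j)!$ is regarded as an entire
function of $x$. It lies in $[-1,1]$ for $x\le0$.

\begin{lemma}\label{lem:entire}
Let $K>0$, and let $\pi$ be a real quadratic polynomial with leading
coefficient $c>0$. Then
\[
\Phi(t)=\bE\tr\cosh\Big(K\sqrt{B+\Pi_t-\pi(t)I}\Big),\qquad t\in\R,
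\]
extends to an entire function. For some finite $C_\Phi$ it satisfies
\[
|\Phi(z)|\le C_\Phi\exp\{(K\sqrt c+K^2/4)|z|\}.
\]
\end{lemma}

\begin{proof}
Let $P_j(t)=\bE\tr(B-\pi(t)I+\Pi_t)^j$. By \eqref{eq:cum} and the
moment--cumulant formula, $P_j(t)$ is a sum over the partitions of
$\{1,\dots,j\}$ of integrated traces of products of $j$ matrices. A
singleton places $B-\pi(t)I$ at its position. A block of size $i\ge2$
places a common matrix $A$ at its positions, and $A$ is integrated against
$t^{i-2}\mu$. In particular, $P_j$ is a polynomial.

Fix $x\ge1$. Let $a=\|B\|+\max_{|z|\le x}|\pi(z)|$, and let
$\zeta=x(N-\bE N)$, where $N$ is Poisson with mean $\mu(\bH_d)/x^2$. The
$i$th cumulant of $\zeta$ is $x^{i-2}\mu(\bH_d)$ for $i\ge2$. Bounding each
trace by $d$ times the product of the norms, we find that
$|P_j(z)|\le d\,\bE(a+\zeta)^j$ for complex $|z|\le x$. Since
$K\sqrt{|\zeta|}\le|\zeta|/x+K^2x/4$,
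\[
\sum_j\frac{K^{2j}}{(2j)!}\max_{|z|\le x}|P_j(z)|
\le d\,\bE e^{K\sqrt{a+|\zeta|}}
\le d\,e^{K\sqrt a+K^2x/4}\,\bE e^{|N-\bE N|}.
\]
The last expectation is bounded uniformly in $x\ge1$, and
$\sqrt a\le\sqrt c\,x+O(1)$. So the series defines an entire function with
the stated growth. It agrees with $\Phi$ on $\R$ by Fubini's theorem,
because $\|\Pi_t\|$ has exponential moments.
\end{proof}

\begin{lemma}[Approximate convexity]\label{lem:convex}
Let $t_0\in\R$, $w>0$ and $\bar\kappa=\kappa(|t_0|+w)$. Let $p$ be a real
quadratic polynomial with leading coefficient $c>0$. If
$\Lambda(t)\le p(t)$ whenever $|t-t_0|\ge w$, then
\[
\Lambda(t_0)\le p(t_0)+cw^2+8(cw^2\ell\bar\kappa)^{1/2}+20\ell\bar\kappa .
\]
\end{lemma}

\begin{proof}
Define $\Phi$ as in Lemma~\ref{lem:entire}, with
\[
K^2=\ell/\bar\kappa,\qquad\pi(t)=p(t)+K^2\kappa(t)^2/4 .
\]
The leading coefficient of $\pi$ is $c+4K^2\ell^2$. Hence $\Phi$ has
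exponential type at most $\tau=K\sqrt c+3K^2\ell$. Since
$\bar\kappa\ge4\ell w$, we have $\tau w\le K\sqrt c\,w+\ell$.

Let $|t-t_0|\ge w$. Every eigenvalue $x$ of $B+\Pi_t-\pi(t)I$ satisfies
$x\le\xi_t-K^2\kappa(t)^2/4$. If $x>0$, then
\[
K\sqrt x\le\frac x{\kappa(t)}+\frac{K^2\kappa(t)}4
\le\frac{\xi_t}{\kappa(t)} .
\]
It follows that $|\Phi(t)|\le d(1+e)\le4d$. By Lemma~\ref{lem:PL},
\[
|\Phi(t_0)|\le4d\exp(K\sqrt c\,w+\ell).
\]

Let $y=\Lambda(t_0)-\pi(t_0)-2\bar\kappa$, and suppose that $y>0$. With
probability at least $1/2$ we have $\xi_{t_0}\ge-2\bar\kappa$, and then the
top eigenvalue contributes at least $e^{K\sqrt y}/2$ to the trace. Every
eigenvalue contributes at least $-1$. Thus
$\Phi(t_0)\ge e^{K\sqrt y}/4-d$. Comparing the two bounds,
\[
K\sqrt y\le K\sqrt c\,w+\ell+\log(20d)\le K\sqrt c\,w+4\ell .
\]
So $y\le\{\sqrt c\,w+4(\ell\bar\kappa)^{1/2}\}^2$, and this is also true
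when $y\le0$. Finally, $\pi(t_0)\le p(t_0)+\ell\bar\kappa/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Fix $t_1\in\R$. Put $\kappa_1=\kappa(t_1)\ge2s$, $\eps=1/(2\ell)$ and
\[
x(t)=\ell|t-t_1|/\kappa_1,\qquad
\omega(t)=a\kappa_1\{x(t)^\eps+x(t)^{1-\eps}\},
\]
where $a=C_*\ell^3$ and $C_*\ge1$ is a large universal constant. By
Lemma~\ref{lem:crude}, $\Lambda-\omega$ is continuous and tends to
$-\infty$ at infinity. Let $t_0$ be a maximizer, and write $x_0=x(t_0)$ and
$\omega_0=\omega(t_0)$. We claim that $x_0\le e^{-3\ell}$.

If $x_0\ge e^{3\ell}$, then $\omega_0\ge\kappa_1x_0^{1/2}>2ds$. By
Lemma~\ref{lem:crude} this gives $\Lambda(t_0)-\omega_0<\Lambda(t_1)$,
which contradicts maximality.

Suppose that $e^{-3\ell}<x_0<e^{3\ell}$. Let $w=|t_0-t_1|/2$ and
$\bar\kappa=\kappa(|t_0|+w)$. Then $\bar\kappa\le\kappa_1(1+6x_0)$, while
$x_0^\eps+x_0^{1-\eps}\ge e^{-3/2}(1\vee x_0)$. Hence
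\begin{equation}\label{eq:omega}
\omega_0\ge a\bar\kappa/32 .
\end{equation}
For $\alpha\in\{\eps,1-\eps\}$ and $|u-1|\ge1/2$, we have
\begin{equation}\label{eq:elem}
|u|^\alpha\le1+\alpha(u-1)-\eps/36+4\{(u-1)^2-1/4\}.
\end{equation}
Indeed, on $u\ge0$ the function $1+\alpha(u-1)-u^\alpha$ is convex and
vanishes to second order at $1$. Its second derivative is at least
$2\eps/9$ on $[1/2,3/2]$, so the function is at least $\eps/36$ when
$|u-1|\ge1/2$. For $u<0$, put $y=1-u>1$. The left side of \eqref{eq:elem}
is at most $y$, and the right side is at least $4y^2-y-1/36\ge y$.

Write $t=t_1+u(t_0-t_1)$, so that $x(t)=|u|x_0$, and $|t-t_0|\ge w$ means
$|u-1|\ge1/2$. By maximality,
$\Lambda(t)\le\Lambda(t_0)+\omega(t)-\omega_0$. Apply \eqref{eq:elem} to
both terms of $\omega(t)$. For a suitable constant $\omega_1$ and all
$|t-t_0|\ge w$, we get
\[
\Lambda(t)\le p(t):=\Lambda(t_0)+\omega_1(u-1)-\eps\omega_0/36
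+4\omega_0\{(u-1)^2-1/4\}.
\]
The leading coefficient $c$ of $p$ satisfies $cw^2=\omega_0$, and
$p(t_0)+cw^2=\Lambda(t_0)-\eps\omega_0/36$. Lemma~\ref{lem:convex} yields
\[
\eps\omega_0/36\le8(\omega_0\ell\bar\kappa)^{1/2}+20\ell\bar\kappa .
\]
Therefore $\omega_0\le C\ell^3\bar\kappa$, with $C$ independent of $C_*$.
This contradicts \eqref{eq:omega} when $C_*$ is large, and the claim is
proved.

By the claim and Lemma~\ref{lem:crude},
\[
\Lambda(t_0)-\Lambda(t_1)\le C\kappa_1(\ell d^2e^{-3\ell})^{1/3}
\le C\kappa_1 .
\]
Since $x^\eps+x^{1-\eps}\le1+x$, maximality gives, for every $t$,
\[
\Lambda(t)-\Lambda(t_1)\le C\kappa_1+\omega(t)
\le C\ell^3\{\kappa(t_1)+\ell|t-t_1|\}.
\]
Take $(t_1,t)=(0,r)$ and $(t_1,t)=(r,0)$.
\end{proof}

\section{Some technical tools}\label{sec:tools}

\begin{lemma}\label{lem:laplace}
Let $T=\sum_iT_i$ be a finite sum of independent centered elements of
$\bH_d$.

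\textup{(a)} Suppose that each $T_i$ is Gaussian, or has norm at most $r$,
or is compound Poisson with jumps of norm at most $r$. Let
$v=\sum_i\|\bE T_i^2\|$. Then $\bE\tr e^{\theta T}\le de^{\theta^2v}$ for
$|\theta|\le1/r$. Consequently, for $0<\theta\le1/r$,
\[
\bE\lambda(T)\le\theta^{-1}\log d+\theta v,\qquad
\bE\|T\|\le\theta^{-1}\log(2d)+\theta v .
\]

\textup{(b)} If $T$ is Gaussian, then
$\bE\|T\|\le C(\ell\|\bE T^2\|)^{1/2}$. In general,
$\bE\|T\|\le C(\ell\sum_i\bE\|T_i\|^2)^{1/2}$.
\end{lemma}

\begin{proof}
This is the method of Ahlswede and Winter \cite{AW02}. The
Golden--Thompson inequality gives
$\bE\tr e^{\theta T}\le d\prod_i\|\bE e^{\theta T_i}\|$. For bounded
summands, use $e^x\le1+x+x^2$ on $[-1,1]$. The other two kinds are limits
in law of sums of bounded i.i.d.\ terms, and Fatou's lemma applies. For
(b), optimize over $\theta$ in the Gaussian case. The general case follows
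by symmetrizing with Gaussian multipliers and conditioning on the $T_i$.
\end{proof}

\begin{lemma}\label{lem:soft}
Let $F_\beta(Y)=\beta^{-1}\log\tr e^{\beta Y}$. Then
$0\le F_\beta-\lambda\le\beta^{-1}\log d$. For $Y,A\in\bH_d$, the map
$z\mapsto F_\beta(Y+zA)$ is analytic for $|z|\le1/(4\beta\|A\|)$, and there
$|F_\beta(Y+zA)-F_\beta(Y)|\le1/(2\beta)$. In particular,
$|\partial_A^3F_\beta|\le C\beta^2\|A\|^3$.
\end{lemma}

\begin{proof}
By Duhamel's formula and H\"older's inequality for Schatten norms, the
$j$th derivative of $z\mapsto\tr e^{\beta(Y+zA)}$ at $0$ is at most
$(\beta\|A\|)^j\tr e^{\beta Y}$ in absolute value. On the stated disc,
$\tr e^{\beta(Y+zA)}/\tr e^{\beta Y}$ is thus within $e^{1/4}-1$ of $1$.
Take logarithms and use Cauchy's estimate.
\end{proof}

\begin{lemma}\label{lem:PL}
Let $\Phi$ be entire with $|\Phi(z)|\le C_\Phi e^{\tau|z|}$. If
$|\Phi(t)|\le D$ for all real $t$ with $|t-t_0|\ge w$, then
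$|\Phi(t_0)|\le De^{\tau w}$.
\end{lemma}

\begin{proof}
This is classical. Take $t_0=0$. As $\Phi$ is bounded on $\R$, the function
$|\Phi(z)|e^{-\tau|\operatorname{Im}z|}$ is bounded
\cite[Theorem 6.2.4]{Boas}. On the plane slit along
$\{t\in\R:|t|\ge w\}$, the principal branch of $\sqrt{w^2-z^2}$ is analytic
and has real part at least $|\operatorname{Im}z|$. So
$\Phi(z)\exp(-\tau\sqrt{w^2-z^2})$ is bounded there, with boundary values
of modulus at most $D$. Apply the Phragm\'en--Lindel\"of principle.
\end{proof}

\begin{lemma}\label{lem:coef}
For $1\le h\le k$ there is a finitely supported signed measure $m_h$ on
$[-1,1]\setminus\{0\}$, of total variation at most $(ek/h)^h$, such that
$\int u^i\,dm_h=1\{i=h\}$ for $1\le i\le k$.
\end{lemma}

\begin{proof}
Let $p$ be a polynomial of degree at most $k$ with $|p|\le1$ on $[-1,1]$.
Bernstein's inequality gives
$|p(z)|\le(|z|+\sqrt{1+|z|^2})^k\le e^{k|z|}$. By Cauchy's estimate on
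$|z|=h/k$, the coefficient of $u^h$ in $p$ is at most $(ek/h)^h$ in
absolute value. The dual unit ball of this finite-dimensional space of
polynomials is the convex hull of the point evaluations and their
negatives. Represent the coefficient functional in this way, and discard
any atom at $0$.
\end{proof}

\begin{lemma}[Strassen's theorem]\label{lem:strassen}
Let $V$ be a random vector in $\R^J$ and $\mu$ a law on $\R^J$ such that
$\bP(V\in E)\le\mu(E^\delta)+\gamma$ for all Borel sets $E$. Given an
independent uniform variable, there is $V'$ with law $\mu$ and
$\bP(\max_j|V_j-V_j'|>\delta)\le\gamma$.
\end{lemma}

\begin{proof}
A joint law exists by \cite[Theorem 11.6.2]{Dudley}. Sample $V'$ from its
conditional law given $V$.
\end{proof}

\end{document}
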